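# Quasiconformal maps of free Carnot groups and H-type groups are smooth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kleiner, Müller and Xie conjectured that quasiconformal homeomorphisms between open subsets of a rigid Carnot group are smooth. We prove this for all rigid free Carnot groups, of every rank and step, and for all H-type groups with centre of dimension at least 3. We also prove the global form of Xie's bi-Lipschitz conjecture for all Carnot groups with two generators. The proof derives regularity from a positivity property of Lie algebra cohomology.

## 1. Introduction

Let $G$ be a Carnot group with Lie algebra $\mathfrak g=V_1\oplus\dots\oplus V_s$. It is *rigid* if the smooth contact vector fields on each connected open set form a finite-dimensional space. By Ottazzi and Warhurst [OW], this holds if and only if $\operatorname{rank}\operatorname{ad}_X\ge2$ for every nonzero $X\in V_1\otimes\mathbb C$. The following conjectures are stated in [KMX1].

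**Regularity Conjecture.** If $G$ is rigid, every quasiconformal homeomorphism between open subsets of $G$ is $C^\infty$.

**Xie's Conjecture.** If $G$ is not $\mathbb R^n$ or a Heisenberg group, quasiconformal homeomorphisms between open subsets are locally bi-Lipschitz, and those of $G$ onto itself are bi-Lipschitz.

**Previous results.** The Regularity Conjecture is known in these cases:

- the graded automorphisms act conformally on $V_1$ (Pansu [P] for the quaternionic and octonionic Heisenberg groups, Capogna–Cowling [CC] in general);
- $G$ is the group of unipotent upper triangular matrices of size at least 4, with complex and quaternionic analogues [KMX3];
- $G$ is a product of groups for which it holds [KMX1].

In an arbitrary rigid group it is known for maps assumed to be $C^2$ [OW], or $C^1$ or bi-Lipschitz in the Euclidean sense (Lelmi [L]; see also Austin [A] for the $(2,3,5)$ group). Xie's Conjecture is known for nonrigid groups [KMX2]. Its global form is known when the graded automorphisms act reducibly on $V_1$ (Le Donne–Xie [LX]).

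Two standard families of rigid groups are free Carnot groups [W] and H-type groups [R]. To my knowledge, the Regularity Conjecture was open for every rigid free Carnot group, even for bi-Lipschitz maps, and for H-type groups outside the list above.

**Theorem 1.** Let $G$ be one of the following.

- **(a)** A Carnot group, other than $\mathbb R^n$ and the first Heisenberg group, for which every element of $GL(V_1)$ extends to an automorphism. This includes the free Carnot groups of rank $n\ge2$ and step $s\ge2$ with $(n,s)\ne(2,2)$.
- **(b)** An H-type group with centre of dimension at least 3.
- **(c)** A rigid Carnot group with $\dim V_1=2$ whose graded automorphisms act irreducibly on $V_1$.

Then every quasiconformal homeomorphism between open subsets of $G$ is $C^\infty$.

**Corollary 2.** (i) Xie's Conjecture holds for these groups, and their global quasiconformal homeomorphisms are affine.

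(ii) Let $G$ be any Carnot group with $\dim V_1=2$, other than $\mathbb R^2$ and the first Heisenberg group. Then every quasiconformal homeomorphism $G\to G$ is bi-Lipschitz.

*Proof.* Smooth contact diffeomorphisms are locally bi-Lipschitz, and smooth global quasiconformal maps of rigid groups are affine [CO]. This gives (i). Part (ii) follows from [KMX2] if $G$ is nonrigid, from [LX] if $V_1$ is reducible, and from (i) otherwise. ∎

The conjectures for arbitrary rigid groups are not settled here.

**Method.** Vitagliano [V] studies the symmetries of a distribution of any codimension through a closed homogeneous form of high degree on a cone over the manifold, where the radial direction supplies a contracting homotopy. Our construction for nonsmooth symmetries has a formal resemblance to this, although no theorem of [V] is needed. To a quasiconformal map $g$ we attach a closed form on the cone $G\times\mathbb R_+$, compatible with dilations and quadratic in the deviation of $g$ from a translation. Radial integration gives a Caccioppoli inequality. We apply it to the conjugates of left translations by the given map.

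We also use the centre-of-mass mollification of [KMX1] and the push-forward of right-invariant fields from [OW, L, A]. Deriving regularity from a coercive null Lagrangian is modelled on Šverák's work in the plane [S].

## 2. A criterion for regularity

Fix an inner product on $\mathfrak g$ with orthogonal layers. Put $n=\dim V_1\ge2$, $N=\dim G$, $Q=\sum j\dim V_j$ and $Q'=Q/(Q-1)$. We write $\delta_t$ for dilations, $\ell_a$ for left translations, and $|a|=|\log a|$. Balls $B(y,R)$ are Carnot–Carathéodory balls, and $B_R=B(1,R)$. Sobolev spaces are horizontal unless stated otherwise, and $d_H$ is the horizontal differential.

The graded automorphisms form a real algebraic subgroup $\operatorname{Aut}\subset GL(V_1)$. For $A\in\operatorname{Aut}$, the operator norm $|A|$ and the trace refer to $V_1$, while $\det A$ is the determinant on all of $\mathfrak g$. Put
$$L=\{A\in \operatorname{Aut}:\det A>0\},\qquad L_K=\{A\in L:|A||A^{-1}|\le K\},$$
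$$e(A)=|A-I|^2+|A-I|^Q.$$
The set $L_K\cap\{|A|=1\}$ is compact, so $\det A\asymp|A|^Q$ on $L_K$.

A left-invariant form $\alpha$ has *weight* $w$ if $\delta_t^*\alpha=t^w\alpha$. A *null function* is a function $q$ on $L$ given by a finite sum
$$q(A)\,\mathrm{vol}=\sum_i(A^*\alpha_i-\alpha_i)\wedge(A^*\beta_i-\beta_i).\tag{1}$$
Here $\alpha_i,\beta_i$ are closed left-invariant forms whose degrees add up to $N$ and whose weights add up to $Q$. Null functions form a vector space. Call $G$ *coercive* if for every $K$ there is a null function $q$ with $q\ge e$ on $L_K$. This does not depend on the inner product.

**Theorem 3.** If $G$ is rigid and coercive, every quasiconformal homeomorphism between open subsets of $G$ is $C^\infty$.

We use the following standard facts [P, HK, KMX1].

- Quasiconformal homeomorphisms are locally quasisymmetric, locally Hölder and in $W^{1,Q}_{\rm loc}$. Locally, their inverses and compositions are quasiconformal.
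- The Pansu differential $Df\in\operatorname{Aut}$ exists almost everywhere and gives the weak horizontal derivative. The quantity $|Df||Df^{-1}|$ is locally essentially bounded, and the sign of $\det Df$ is the local degree.
- These maps preserve null sets and $W^{1,Q}_{\rm loc}$. The chain rule and the change of variables formula hold.

We also use the Poincaré inequality on balls [J] and the compactness of $W^{1,2}(B)\subset L^1(B)$ for a ball $B$ [GN].

Define $\operatorname{cof}A=(\det A)A^{-1}|_{V_1}$. Then $\operatorname{cof}(AA')=\operatorname{cof}A'\operatorname{cof}A$. The map $\operatorname{cof}$ is a diffeomorphism of $L$, with inverse $F\mapsto(\det F)^{1/(Q-1)}F^{-1}|_{V_1}$. Taylor expansion near $I$ and homogeneity give linear maps $\Lambda,\Lambda'$ of $\operatorname{End}V_1$ such that on $L_K$
$$|\operatorname{cof}A-I|\le C(|A-I|+|A-I|^{Q-1}),\tag{2}$$
$$|\operatorname{cof}A-I-\Lambda(A-I)|+|A-I-\Lambda'(\operatorname{cof}A-I)|\le Ce(A).\tag{3}$$

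## 3. A Caccioppoli inequality

In this section $G$ is coercive. Fix $K$ and a null function (1) with $q\ge e$ on $L_K$. Constants may depend on these data.

Call a quasiconformal embedding $g:\Omega\to G$ *$K$-regular* if $Dg\in L_K$ almost everywhere and
$$\operatorname{diam}g(B)\le K|g(B)|^{1/Q}\quad\text{for all balls }B\subset\Omega.$$
This class is invariant under left translations and dilations of the source and the target. Put
$$E(g;S)=\int_Se(Dg),\qquad v(y)=\log\big(g(y)y^{-1}\big).$$
The Maurer–Cartan form of $g(y)y^{-1}$ is $\operatorname{Ad}_y(g^{-1}dg-y^{-1}dy)$. Hence
$$Xv=\Phi(v)\operatorname{Ad}_y\big((Dg-I)X\big)\qquad(X\in V_1),\tag{4}$$
where $\Phi(v)=\operatorname{ad}_v/(1-e^{-\operatorname{ad}_v})$ is polynomial in $v$ and $\Phi(0)=I$.

### The form on the cone

Let $\kappa$ be a smooth probability density supported in $B_{1/2}$, with $\kappa(z^{-1})=\kappa(z)$. For a continuous map $g$, let $\Gamma(y,t)$ be the point $p\in G$ satisfying
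$$\int\log\big(p^{-1}g(y\,\delta_tz)\big)\,\kappa(z)\,dz=0.$$
By the Baker–Campbell–Hausdorff formula, this equation can be solved uniquely, layer by layer. The solution $\log p$ is a polynomial in finitely many integrals
$$\int P(\log g(z))\,t^{-Q}\kappa\big(\delta_{1/t}(y^{-1}z)\big)\,dz,$$
with $P$ polynomial. Thus $\Gamma$ is smooth and has the following property.

**(M)** Fix $t$, let $y$ range over a bounded set, and let $g$ range over a uniformly bounded family. Then the 1-jet of $\Gamma$ at $(y,t)$ is a bounded Lipschitz function of $\log g\in L^1(B(y,t))$.

By uniqueness, the construction is equivariant under left translations and dilations. If $g=\ell_b\circ A$ with $A\in\operatorname{Aut}$, then $\Gamma(y,t)=g(y)$.

Regard $\alpha_i,\beta_i$ also as forms in the variables $(y,t)$, through the projection to $y$. Define the closed $N$-form
$$\Xi=\sum_i(\Gamma^*\alpha_i-\alpha_i)\wedge(\Gamma^*\beta_i-\beta_i).$$
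Both factors vanish when $g$ is a left translation. Compare $g(z)=\exp(v(z))z$ with $\ell_{\exp v_0}$. Under the assumptions of (M), for bounded $v_0\in\mathfrak g$, we get
$$|\Xi(y,t)|\le C_t\|v-v_0\|^2_{L^1(B(y,t))}.\tag{5}$$

**Lemma 4.** Let $g$ be $K$-regular on $\Omega$, and let $\varepsilon(y,t)$ be the mean of $e(Dg)$ on $B(y,t)\subset\Omega$. For $t\le1$,
$$|\Xi(y,t)|\le C\varepsilon(y,t).$$
For almost every $y$, the coefficient of $\mathrm{vol}$ in $\Xi(y,t)$ tends to $q(Dg(y))$ as $t\to0$.

*Proof.* First let $y=g(y)=1$ and $t=1$, and put $\lambda=(1+\varepsilon)^{1/Q}$. Regularity and change of variables give $\operatorname{diam}g(B_1)\le C\lambda$.

Suppose $\varepsilon\ge1$. Applying (M) to $\delta_{1/\lambda}\circ g$ gives $|\Gamma^*\alpha|\le C\lambda^w$ for $\alpha$ of weight $w$. Hence $|\Xi|\le C\lambda^Q\le C\varepsilon$.

Suppose $\varepsilon\le1$. Then $g$ is uniformly bounded. By (4) and the Poincaré inequality, $v$ is within $C\varepsilon^{1/2}$ of its mean in $L^1(B_1)$. Now (5) gives $|\Xi|\le C\varepsilon$.

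In general, put $\tilde g(z)=\delta_{1/t}(g(y)^{-1}g(y\delta_tz))$ and $\Sigma(z,r)=(y\delta_tz,tr)$. Equivariance gives $\tilde\Xi=t^{-Q}\Sigma^*\Xi$. So $\Xi(y,t)$ and $\tilde\Xi(1,1)$ have the same coefficient of $\mathrm{vol}$. For $X\in V_j$, the coefficient of $dt\wedge\iota_X\mathrm{vol}$ in $\Xi(y,t)$ is $t^{j-1}$ times the corresponding coefficient of $\tilde\Xi(1,1)$. This proves the bound.

At a point of Pansu differentiability, $\tilde g\to Dg(y)$ uniformly on $B_1$. Then (M) gives the limit. ∎

**Lemma 5.** Let $g$ be $K$-regular on $B_4$, with $\operatorname{dist}(g(y),y)\le1$ for all $y$. Let $\bar v$ be the mean of $v$ on $B_3$. For $0<\rho<1$,
$$E(g;B_1)\le C\rho\,E(g;B_3)+C_\rho\|v-\bar v\|^2_{L^1(B_3)}.$$

*Proof.* Take $0\le\psi\in C_c^\infty(B_2)$ with $\psi=1$ on $B_1$, and put $\mathcal I(t)=\int_{B_2\times\{t\}}\psi\,\Xi$. Since $\Xi$ is closed, Stokes' theorem and Lemma 4 give, for $0<\sigma<\rho$,
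$$|\mathcal I(\rho)-\mathcal I(\sigma)|=\Big|\int_{B_2\times[\sigma,\rho]}d\psi\wedge\Xi\Big|\le C\int_0^\rho\!\!\int_{B_2}\varepsilon(y,t)\,dy\,dt\le C\rho\,E(g;B_3).$$
As $\sigma\to0$, we have $\varepsilon(\cdot,\sigma)\to e(Dg)$ in $L^1(B_2)$. By Lemma 4 and generalized dominated convergence,
$$\mathcal I(\sigma)\to\int\psi\,q(Dg)\ge E(g;B_1).$$
Finally, (5) bounds $\mathcal I(\rho)$. ∎

Fix a sequence $h_i\in C_c^\infty(B_3)$ that is dense in $L^2(B_3)$.

**Lemma 6.** For every $\theta>0$ there is an integer $m$ with the following property. If $g$ is $K$-regular on $B_4$ and $\operatorname{dist}(g(y),y)\le1/m$ for all $y$, then
$$E(g;B_1)\le\theta E(g;B_4)+m\sum_{i\le m}\Big|\int h_i\,(\operatorname{cof}Dg-I)\Big|^2.$$

*Proof.* Suppose $g_m$ is a counterexample for each $m$, and put $\eta_m=E(g_m;B_4)^{1/2}$. This number is positive, and it is finite because $g_m(B_4)\subset B_5$. For each $i$,
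$$\int h_i(\operatorname{cof}Dg_m-I)=o(\eta_m).$$

We claim that $\|v_m-\bar v_m\|_{L^1(B_3)}=o(\eta_m)$ along a subsequence. Since $v_m\to0$ uniformly, this is clear unless $\eta_m\to0$. In that case (3) gives $\int h_i(Dg_m-I)=o(\eta_m)$. So the bounded sequence $(Dg_m-I)/\eta_m$ tends weakly to $0$ in $L^2(B_3)$. By (4), so does $d_Hv_m/\eta_m$. The Poincaré inequality and the compact embedding prove the claim.

Lemma 5 with $C\rho\le\theta/2$ now gives $E(g_m;B_1)\le\theta\eta_m^2$ for some large $m$. This is a contradiction. ∎

## 4. Proof of Theorem 3

Let $f$ be quasiconformal near $x_0$. After composing with an automorphism, we may assume $\det Df>0$ almost everywhere. Put
$$g_a=f\circ\ell_a\circ f^{-1},\qquad E_a(S)=E(g_a;S),\qquad F=\operatorname{cof}Df.$$

Fix a small ball $B^*$ centred at $f(x_0)$, of radius at most 1. For small $a$, the maps $g_a$ are uniformly quasisymmetric near $\overline{B^*}$. So they are $K$-regular on $B^*$ for a single $K$, and $E_a(B^*)\le C$. Hölder continuity gives $\gamma\in(0,1]$ with
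$$\operatorname{dist}(f(ax),f(x))\le C_0|a|^\gamma\tag{6}$$
for small $a$ and for $x$ in a fixed neighbourhood of $f^{-1}(\overline{B^*})$.

We have $|F|^{Q'}\le C\det Df$, and the chain rule gives
$$F(ax)-F(x)=F(x)\,(\operatorname{cof}Dg_a-I)(f(x)).\tag{7}$$
For $X\in V_1$, the horizontal field $FX$ is divergence free. Indeed, for every test function $\phi$,
$$\int d_H\phi(FX)\,dx=\int X(\phi\circ f^{-1})\,dy=0.$$
By density, the left side vanishes for all compactly supported $\phi\in W^{1,Q}$.

### Step 1: an estimate on each ball

Put $M=Q+4/\gamma$. We show that for every $\theta>0$ there is $C_\theta$ such that
$$E_a(B(y,R))\le2\theta E_a(B(y,4R))+C_\theta R^{-M}|a|^2\quad\text{whenever }B(y,4R)\subset B^*.\tag{8}$$

Take $m$ from Lemma 6. If $C_0|a|^\gamma>R/m$, then $R^{-M}|a|^2$ is bounded below, and (8) follows from $E_a(B^*)\le C$.

Otherwise put $E=E_a(B(y,4R))$. Since $g_a(B(y,4R))\subset B(y,5R)$, we have $E\le CR^Q$. Rescaling Lemma 6 gives
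$$E_a(B(y,R))\le\theta E+mR^{-Q}\sum_{i\le m}\Big|\int h_i^{y,R}(\operatorname{cof}Dg_a-I)\Big|^2,\tag{9}$$
where $h_i^{y,R}(z)=h_i(\delta_{1/R}(y^{-1}z))$. For the rest of this step, constants may depend on $m$.

Fix $h=h_i^{y,R}$ and unit vectors $X\in V_1$, $\xi\in V_1^*$. Extend $\xi$ by zero on the higher layers. Put
$$D=f^{-1}(B(y,4R)),\quad\varphi=h\circ f,\quad\chi=\xi\big(\log(y^{-1}f)\big),\quad\zeta(x)=(F(ax)-F(x))X.$$
The field $\zeta$ is divergence free, and $d_H\chi=\xi\circ Df$. By (7) and change of variables,
$$T:=\int h\,\xi\big((\operatorname{cof}Dg_a-I)X\big)=\int_D\varphi\,d_H\chi(\zeta).$$
Change of variables also gives $\|d_H\varphi\|_Q\le C$ and $\|d_H\chi\|_{L^Q(D)}\le CR$. By (7), (2), Hölder's inequality and $E\le CR^Q$,
$$\|\zeta\|_{L^{Q'}(D)}\le C\|\operatorname{cof}Dg_a-I\|_{L^{Q'}(B(y,4R))}\le CR^{Q/2-1}E^{1/2}.$$

Let $\epsilon>0$ be small, and put $\sigma=(\epsilon R)^{1/\gamma}$. Define $\varphi_\sigma(x)=\int\varphi(bx)k_\sigma(b)\,db$, where $k_\sigma$ is a standard Euclidean mollifier supported in $\{|b|\le\sigma\}$. Define $\chi_\sigma$ in the same way. This mollification commutes with $d_H$, so $\|d_H\varphi_\sigma\|_Q\le C$. By (6), $\varphi_\sigma$ has compact support in $D$, and
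$$|\varphi-\varphi_\sigma|\le C\epsilon,\qquad|\chi-\chi_\sigma|\le C\epsilon R.$$

Testing $\operatorname{div}\zeta=0$ against $\varphi_\sigma(\chi-\chi_\sigma)$ gives
$$T=\int(\varphi-\varphi_\sigma)\,d_H\chi(\zeta)-\int(\chi-\chi_\sigma)\,d_H\varphi_\sigma(\zeta)+\int\varphi_\sigma\,d_H\chi_\sigma(\zeta).$$
The first two terms are bounded by $C\epsilon R^{Q/2}E^{1/2}$. In the third, move the translation by $a$ from $F$ to $\varphi_\sigma d_H\chi_\sigma$. This smooth function has Euclidean gradient at most $C\sigma^{-2}$, and $F$ is locally integrable. Therefore
$$|T|\le C\epsilon R^{Q/2}E^{1/2}+C(\epsilon R)^{-2/\gamma}|a|.$$
Insert this in (9), and choose $\epsilon$ small in terms of $\theta$ and $m$. This proves (8).

### Step 2: absorption

Put
$$\mathcal S=\sup\{R^ME_a(B(y,R)):B(y,2R)\subset B^*\},$$
which is finite. Each such $B(y,R)$ is covered by at most $N_0=N_0(G)$ balls $B(y_i,R/8)$ with $y_i\in B(y,R)$. The balls $B(y_i,R/2)$ are admissible in the supremum. So (8) gives
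$$\mathcal S\le N_0\big(2^{M+1}\theta\,\mathcal S+8^MC_\theta|a|^2\big).$$
Since $M$ does not depend on $\theta$, we can choose $\theta$ to absorb the first term. On the ball $B'$ concentric with $B^*$ and of half its radius,
$$E_a(B')\le C|a|^2.\tag{10}$$

### Step 3: linearization

Fix $W\in\mathfrak g$, let $a=\exp(tW)$, and let $v_t(y)=\log(g_a(y)y^{-1})$. Then $v_t\to0$ uniformly as $t\to0$. Let $\bar v_t$ be its mean on $B'$. By (10), (4) and the Poincaré inequality, along a sequence $t\to0$,
$$\frac{Dg_a-I}{t}\rightharpoonup P_W\ \text{ in }L^2(B';\operatorname{End}V_1),\qquad\frac{v_t-\bar v_t}{t}\rightharpoonup v\ \text{ in }W^{1,2}(B').$$
The limits satisfy $Xv=\operatorname{Ad}_y(P_WX)$ for $X\in V_1$.

Let $Z$ be the vector field with components $u=\operatorname{Ad}_{y^{-1}}v$ in the left-invariant frame. In the sense of distributions, $[X,Z]$ has components
$$Xu+[X,u]=P_WX\in V_1.$$
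So $Z$ is a weak contact field. Its mollifications by left translations are smooth contact fields. By rigidity, on any smaller ball they lie in a fixed finite-dimensional space, and hence so does $Z$. (This is the argument of [L, A].) Thus $Z$ and $P_W$ are smooth.

By (2), (3) and (10), $(\operatorname{cof}Dg_a-I)/t\rightharpoonup\Lambda P_W$ in $L^{Q'}(B')$. The operator $\Psi\mapsto F\cdot(\Psi\circ f)$ is bounded from $L^{Q'}(B')$ to $L^{Q'}(f^{-1}(B'))$. Divide (7) by $t$ and pass to the limit. We obtain
$$W^RF=F\cdot\big((\Lambda P_W)\circ f\big)\quad\text{on }f^{-1}(B'),\tag{11}$$
where $W^R$ is the right-invariant field of $W$.

The fields $W^R$ span the tangent bundle, and the coefficients in (11) are continuous. Repeated Euclidean Sobolev embedding shows that $F$ is continuous, and then $C^1$. Along smooth curves $F$ solves a linear ODE, so it is invertible everywhere. Since $L$ is closed in $GL(V_1)$, $F$ takes values in $L$.

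Now $Df$ is a smooth function of $F$. Together with (11), this expresses the horizontal derivatives of the continuous map $(f,F)$ as smooth functions of $(x,f,F)$. By induction, all its iterated horizontal derivatives are continuous. Since $V_1$ generates $\mathfrak g$, the map $f$ is smooth near $x_0$. ∎

## 5. Constructing coercive null functions

Let $\alpha$ be a closed left-invariant form, and let $c$ be a Lie algebra cycle of the same degree and weight. Since $\mathfrak g$ is unimodular, $\beta=\iota_c\mathrm{vol}$ is closed. Put $m(A)=\alpha(Ac)$. The null function of the pair $(\alpha,\beta)$ is
$$\mathcal Tm(A)=(1+\det A)\,m(I)-m(A)-\det A\cdot m(A^{-1}).\tag{12}$$
So $\mathcal Tm$ is a null function whenever $m$ is a linear combination of matrix coefficients of the representation of $L$ on $H_*(\mathfrak g)$. From $H_1(\mathfrak g)=V_1$ we get
$$\tau(A)=n(1+\det A)-\operatorname{tr}A-\det A\cdot\operatorname{tr}A^{-1}.$$

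For $q$ as in (1), put $r_q(A)=\sum_i(|A^*\alpha_i-\alpha_i|+|A^*\beta_i-\beta_i|)$. By bilinearity, for $A,A'$ in a compact subset of $L$,
$$q(A)\ge q(A')-C|A-A'|\big(|A-A'|+r_q(A')\big).\tag{13}$$

### Cycles of even multidegree

Suppose that all invertible diagonal matrices in a basis $x=e_1,\ y=e_2,\dots,e_n$ of $V_1$ lie in $\operatorname{Aut}$. Then $\mathfrak g$ is graded by multidegree in the generators.

Put $y_i=\operatorname{ad}_x^iy$, let $l$ be the largest index with $y_l\ne0$, and let $\mathcal Y=\operatorname{span}(y_0,\dots,y_l)$. Give $y_i\wedge y_j$ the degree $i+j$. Let $\mathcal R$ be the kernel of the bracket $\Lambda^2\mathcal Y\to\mathfrak g$.

**Lemma 7.** Suppose $\mathcal R$ has a nonzero element of degree $\nu_0$. Then $H_3(\mathfrak g)$ has a nonzero class of multidegree $(\nu+1,2,0,\dots,0)$ for some odd $\nu\ge\nu_0$.

*Proof.* The derivation $\operatorname{ad}_x$ acts nilpotently on $\mathcal R$ and raises degree by one. So there is a nonzero $\omega\in\mathcal R$, of some degree $\nu\ge\nu_0$, with $\operatorname{ad}_x\omega=0$.

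Write $\omega=\sum c_i\,y_i\otimes y_{\nu-i}$, over the indices with $0\le i,\nu-i\le l$. The equation $\operatorname{ad}_x\omega=0$ gives $c_i=-c_{i-1}$. Antisymmetry gives $c_{\nu-i}=-c_i$. Hence $\nu$ is odd.

The chain $x\wedge\omega$ is a nonzero cycle of the stated multidegree. A monomial chain of this multidegree has at most one factor $x$ and at most two other factors. So there are no 4-chains of this multidegree, and the cycle is not a boundary. ∎

### A criterion in terms of harmonic forms

Let $\mathcal H=\ker d\cap\ker d^*\subset\Lambda\mathfrak g^*$, and let $O$ be the group of elements of $L$ that are orthogonal on $\mathfrak g$.

**Lemma 8.** Let $S\subset L$ be a closed normal subgroup, stable under transposition, with $\det=1$ on $S$. Let $\mathfrak p$ be the space of symmetric elements of its Lie algebra. Suppose every $A\in L$ can be written $A=\delta_\lambda k\exp Y$ with $k\in O$ and $Y\in\mathfrak p$. Let $O_1$ be the kernel of the action of $O$ on the space $\mathcal H^S$ of $S$-invariant harmonic forms. Assume:

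1. $\mathcal H^S$ contains a nonzero form of weight strictly between $0$ and $Q$.
2. There is an $O_1$-invariant $\omega\in\mathcal H$, of pure degree and weight, with $Y\cdot\omega\ne0$ for all nonzero $Y\in\mathfrak p$.

Then $G$ is coercive.

*Proof.* The group $L$ is stable under transposition, so it preserves the Hodge decomposition. For $\alpha\in\mathcal H$, the function $m_\alpha(A)=\langle A^*\alpha,\alpha\rangle$ is a matrix coefficient as in (12), with $\beta=*\alpha$.

Let $A=\delta_\lambda k\exp Y\in L_K$. Then $Y$ is bounded in terms of $K$. Take an orthonormal basis $\alpha_i$ of $\mathcal H^S$, of pure degrees and weights $w_i$, and put $q_1=\sum\mathcal Tm_{\alpha_i}$. Formula (12) gives
$$q_1(A)=\sum_i\Big[(\lambda^{w_i}-1)(\lambda^{Q-w_i}-1)+\tfrac12(\lambda^{w_i}+\lambda^{Q-w_i})|k^*\alpha_i-\alpha_i|^2\Big].$$
All terms are nonnegative. Put $q_2=-\mathcal Tm_\omega$.

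First let $\frac12\le\lambda\le2$. Choose $k_1\in O_1$ nearest to $k$, and put $\Delta=|\lambda-1|+|k-k_1|$. The compact group $O/O_1$ embeds in $GL(\mathcal H^S)$. Together with assumption 1, this gives
$$q_1(A)\ge c\Delta^2.$$

At $A'=k_1\exp Y$, assumption 2 gives
$$q_2(A')=2\langle(\cosh Y-1)\omega,\omega\rangle\ge|Y\cdot\omega|^2\ge c|Y|^2.$$
Also $r_{q_2}(A')\le C|Y|$, because $k_1$ fixes $\omega$ and $*\omega$. By (13),
$$q_2(A)\ge c|Y|^2-C\Delta^2.$$

Finally, $\tau(k_1)=2n-2\operatorname{tr}k_1\ge|k_1-I|^2$. So (13) gives
$$\tau(A)\ge c|k_1-I|^2-C(\Delta^2+|Y|^2).$$
Choosing first $C_2$ and then $C_1$ large, we obtain $C_1q_1+C_2q_2+\tau\ge ce$ in this range.

For $\lambda\notin[\frac12,2]$, assumption 1 gives $q_1\ge c(1+\lambda^Q)$, while $|q_2|+|\tau|+e\le C(1+\lambda^Q)$. Increasing $C_1$ covers this range too. ∎

To check the assumptions we use weighted Euler characteristics, as in [DS]. By Hodge decomposition, for $k\in O$,
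$$\sum_{j,w}(-1)^jt^w\operatorname{tr}\big(k\mid(\mathcal H^j_w)^S\big)=\sum_{j,w}(-1)^jt^w\operatorname{tr}\big(k\mid(\Lambda^j_w\mathfrak g^*)^S\big),\tag{14}$$
where $j$ is the degree and $w$ the weight.

## 6. Proof of Theorem 1

By Theorem 3, it suffices to show that each group is rigid and coercive.

### (a) Groups with $\operatorname{Aut}=GL(V_1)$

We use the notation of Lemma 7. By symmetry, $[e_i,e_j]\ne0$ for $i\ne j$, so $l\ge1$. If $n=2$, the step is at least 3, and symmetry gives $l\ge2$.

In all cases $\operatorname{rank}\operatorname{ad}_x\ge2$. The group $GL(V_1\otimes\mathbb C)$ acts on $\mathfrak g\otimes\mathbb C$ by automorphisms and is transitive on nonzero horizontal vectors. Hence $G$ is rigid.

Consider the derivation that sends $x$ to $y$ and the other generators to $0$. Applying it to $\operatorname{ad}_x^{l+1}y=0$ gives
$$\sum_{i=0}^{l-1}\operatorname{ad}_x^i(y_0\wedge y_{l-i})\in\mathcal R.$$
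The coefficient of $y_0\wedge y_l$ in this element is $l\ne0$. By Lemma 7, $H_3(\mathfrak g)$ has a nonzero class of multidegree $(2j+2,2,0,\dots,0)$. Here $j\ge0$, and $j\ge1$ if $n=2$.

There are no 3-chains of multidegree $(2j+3,1,0,\dots,0)$, and the class does not involve $e_3,\dots,e_n$. So it is a highest weight vector for $GL(V_1)$. The highest matrix coefficient of the irreducible module it generates is $a_{11}^{2j}(a_{11}a_{22}-a_{12}a_{21})^2$. Translating on both sides shows that all the functions
$$A\mapsto\xi(AX)^{2j}\,\big((\xi\wedge\eta)(AX,AX')\big)^2\qquad(X,X'\in V_1,\ \xi,\eta\in V_1^*)\tag{15}$$
are matrix coefficients of $H_3(\mathfrak g)$.

We now choose a family of polynomials $p$, all homogeneous of the same degree, such that:

- $p(I)=0$, and $p^2$ is a linear combination of the functions (15);
- their common zeros in $GL(V_1)$ are the scalars;
- the common kernel of their differentials at $I$ is $\mathbb RI$.

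For $n\ge3$, take
$$p(A)=\xi(AX)^j(\xi\wedge\eta)(AX,AX')\quad\text{with }\eta(X)=\eta(X')=0.$$
Its differential at $I$ is
$$dp_I(Y)=\xi(X)^j\big(\xi(X)\eta(YX')-\xi(X')\eta(YX)\big).$$
Varying $\xi$ and $\eta$ shows that a common zero $A$, or an element $Y$ of the common kernel, preserves every 2-plane. So it is scalar.

For $n=2$, the powers $\xi^{2j}$ span all homogeneous polynomials of degree $2j$. So we may take
$$p(A)=\xi(AX)\,\eta(AX)^{j-1}(a_{11}a_{22}-a_{12}a_{21})\quad\text{with }\xi(X)=0.$$
A common zero, or an element of the common kernel, preserves every line. Again it is scalar.

Choose finitely many $p_i$ from the family that have the same span, and put $m=\sum p_i^2$. By (12),
$$q_0(A)=-\mathcal Tm(A)=m(A)+\det A\cdot m(A^{-1})$$
is a nonnegative null function.

On $L_K$ we have $\tau\ge ce$ when $|A|$ is small enough or large enough. The remaining $A$ lie in a compact set. For such $A$, let $\mu I$ be the nearest element of $\{\pm|A|I\}\cap L$. Homogeneity and the three properties above give
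$$q_0(A)\ge c|A-\mu I|^2.$$
Negative $\mu$ can occur only when $Q$ is even. Hence
$$\tau(\mu I)=n(\mu-1)(\mu^{Q-1}-1)\ge c(\mu-1)^2.$$
By (13), $\tau(A)\ge c(\mu-1)^2-C|A-\mu I|^2$. Therefore $\tau+C_1q_0\ge ce$ on all of $L_K$ for large $C_1$. So $G$ is coercive.

### (b) H-type groups

Here $\mathfrak g=V_1\oplus V_2$ with $\dim V_2\ge3$. The maps defined by $\langle J_zX,X'\rangle=\langle z,[X,X']\rangle$ satisfy $J_z^2=-|z|^2I$. These groups are rigid [R]. We apply Lemma 8, taking $S$ to be the group of graded automorphisms that act trivially on $V_2$. Its elements are symplectic on $V_1$, so they have determinant 1.

*The decomposition.* A graded automorphism is a pair $(A,B)$ with $A^TJ_zA=J_{B^Tz}$ for all $z$. Taking determinants shows that $B$ is a similarity. After a dilation, $B$ is orthogonal. Inverting the relation then gives $J_z=AJ_{B^Tz}A^T$.

It follows that $S$ is stable under transposition, and that $P=A^TA$ satisfies $PJ_zP=J_z$. Hence $Y=\frac12\log P$ anticommutes with every $J_z$. So $Y\in\mathfrak p$, and $(A\exp(-Y),B)$ is orthogonal, as required.

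*Assumption 1.* We have $(\Lambda\mathfrak g^*)^S=(\Lambda V_1^*)^S\otimes\Lambda V_2^*$. So the polynomial (14) is divisible by $\det_{V_2}(1-t^2k)$. For $k=I$ it has a multiple zero at $t=1$, and therefore differs from $1\pm t^Q$. This proves assumption 1.

*Assumption 2.* The polynomial (14) is nonzero and is the same for all $k\in O_1$. Thus only finitely many numbers occur as eigenvalues of elements of $O_1$ on $V_2$. Since $O_1$ is compact, its image in $O(V_2)$ is finite.

For unit vectors $z,z'$, the map $J_zJ_{z'}$ extends to an element of $O$ that acts on $V_2$ as the product of the corresponding reflections. So the finite image of $O_1$ is normalized by $SO(V_2)$. By connectedness it is centralized by $SO(V_2)$. Since $\dim V_2\ge3$, it lies in $\{\pm I\}$.

Take orthonormal $z_1,z_2$. Each element of $O_1$ conjugates all the $J_z$ to $\pm J_z$ with a common sign, so it commutes with the skew map $J_{z_1}J_{z_2}$. Let $\omega$ be the component of $\langle J_{z_1}J_{z_2}\cdot,\cdot\rangle\in\Lambda^2V_1^*$ orthogonal to $dV_2^*$. It is harmonic and $O_1$-invariant.

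Every $Y\in\mathfrak p$ annihilates $dV_2^*$ and anticommutes with each $J_z$. Hence
$$Y\cdot\omega=2\langle YJ_{z_1}J_{z_2}\cdot,\cdot\rangle,$$
which is nonzero for $Y\ne0$. So $G$ is coercive.

### (c) Two generators

Rigidity implies that the step is at least 3. Let $\mathfrak a=\operatorname{Lie}(\operatorname{Aut})\cap\mathfrak{sl}_2(\mathbb R)$. It is neither a nilpotent line nor a Borel subalgebra, since $\operatorname{Aut}$ would then preserve a line.

If $\mathfrak a=\mathfrak{sl}_2$, the algebraic group $\operatorname{Aut}$ is $GL_2(\mathbb R)$, and (a) applies. If $\mathfrak a=0$ or $\mathfrak{so}(2)$, then $\operatorname{Aut}$ is compact modulo dilations. In that case Lemma 8 applies with an invariant inner product and $S=\{I\}$.

Otherwise $\mathfrak a$ is a split torus, and $\operatorname{Aut}$ is the group of monomial matrices in some basis $x,y$. Choose an inner product that makes the bidegrees orthogonal and is invariant under exchanging $x$ and $y$. We apply Lemma 8 with $S=\{\operatorname{diag}(t,t^{-1}):t>0\}$. The space $\mathcal H^S$ is the sum of the bidegrees $(a,a)$. Put $u=t_1t_2$ and
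$$P(t_1,t_2)=\prod_{a,b}(1-t_1^at_2^b)^{\dim\mathfrak g_{a,b}}=\sum_{j,a,b}(-1)^j\dim\mathcal H^j_{a,b}\,t_1^at_2^b.$$

*Assumption 1.* By symmetry, $\mathfrak g$ has no relations of degree at most 3. If $\mathfrak g_{2,2}=0$, there is therefore a minimal relation of bidegree $(2,2)$, and $\mathcal H^2_{2,2}\ne0$. If $\mathfrak g_{2,2}\ne0$, the part of $P$ with $a=b$ is divisible by $(1-u)(1-u^2)$, so it differs from $1\pm u^{Q/2}$. In both cases assumption 1 holds.

*Assumption 2.* It suffices to find a nonzero $\alpha\in\mathcal H^j_{a,b}$, with $a\ne b$, that is fixed by the diagonal matrices in $O_1$. Its average over $O_1$ is then a suitable $\omega$, because non-diagonal elements move $\alpha$ to bidegree $(b,a)$. In particular, it suffices that $a$ and $b$ be even and distinct. There are three cases, with $l\ge2$ as in Lemma 7.

If $\mathfrak g_{4,2}\ne0$, the part of $P$ that is even in both variables is nonzero and divisible by $1-t_1^4t_2^2$. So it is not a polynomial in $u$, and we are done.

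If $\mathfrak g_{4,2}=0$ and $l\ge3$, then $y_1\wedge y_3\in\mathcal R$. Lemma 7 gives a bidegree $(a,2)$ with $a\ge6$ even.

If $l=2$, then $\operatorname{ad}_x^3y=\operatorname{ad}_y^3x=0$. These relations define the positive part of affine $\mathfrak{sl}_2$ [GK]. That algebra has dimension one in each bidegree $(a,b)\ne(0,0)$ with $a,b\ge0$ and $|a-b|\le1$, and is zero in the others. By symmetry, $\mathfrak g$ is its truncation at step $s$. Hence
$$P=\prod_{i=1}^{\lfloor s/2\rfloor}(1-u^i)\prod_{i=0}^{\lceil s/2\rceil-1}(1-t_1u^i)(1-t_2u^i).$$

- For $s=3,4$, the part with $a-b=2$ is $t_1^2u\prod_i(1-u^i)$. It contains bidegree $(4,2)$.
- For $s=6$, that part is $t_1^2u(1-u^2)(1-u^3)(1-u^6)$. It contains $(6,4)$.
- For $s\ge7$, the lowest term with $a-b=4$ is $t_1^4u^6$, of bidegree $(10,6)$.
- For $s=5$, the part with $a=b$ is $1+u^3+\cdots$. So $\mathcal H_{3,3}\ne0$, and the diagonal elements of $O_1$ lie in $\{\pm I\}$. The part with $a-b=2$ is $t_1^2u(1-u^2)(1-u^6)$. It contains $(3,1)$, on which $\pm I$ acts trivially.

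Thus $G$ is coercive in every case, and Theorem 1 follows. ∎
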